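\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\lx}{\lessapprox}

\title[The mixed fourth moment without hypotheses]{An unconditional asymptotic formula for the mixed fourth moment of automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

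\begin{abstract}
Let $\phi$ be a Hecke--Maass cusp form of level one with spectral parameter $t$, and let $E_T=E(\cdot,\frac12+iT)$. Assuming the Generalized Riemann Hypothesis and the Generalized Ramanujan Conjecture, Guo evaluated the integral of $\phi^2|E_T|^2$ over the modular surface with error $O((\log(t+T))^{1/2+\varepsilon})$. We remove both hypotheses and, keeping all lower order main terms, obtain the error $O(T^{-\delta}(\log t)^{1/2})$. No relation between $t$ and $T$ is required.
\end{abstract}

\maketitle

\section{Introduction}

The random wave model predicts that automorphic forms of large eigenvalue have Gaussian values, and that different forms are independent. We work on $\X=\Gamma\backslash\mathbb H$, where $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, with the measure $d\mu=y^{-2}dx\,dy$ and the positive Laplacian $\Delta$. Throughout, $\phi$ is a real Hecke--Maass cusp form with $\|\phi\|_2=1$ and eigenvalue $\frac14+t^2$, and $E_T(z)=E(z,\frac12+iT)$.

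For second moments the prediction is quantum unique ergodicity, proved by Lindenstrauss \cite{Li} and Soundararajan \cite{So} for cusp forms and by Luo and Sarnak \cite{LS} for Eisenstein series. The regularized fourth moment of $E_T$ was evaluated by Djankovi\'c and Khan \cite{DK}. The fourth moment of $\phi$ was evaluated by Buttcane and Khan \cite{BK} under the Lindel\"of hypothesis. Unconditionally, Ki \cite{Ki} showed that $\|\phi\|_4\ll t^\varepsilon$, and Zhu \cite{Zhu} recently proved that $\|\phi\|_4^4\to9/\pi$.

\subsection{The mixed fourth moment}
Mixed moments of type $(2,2)$ were treated under the Generalized Riemann Hypothesis (GRH) and the Generalized Ramanujan Conjecture (GRC) by Hua, Huang and Li \cite{HHL} for two cusp forms. Under the same hypotheses Guo \cite[Theorem 1.1]{Guo} proved that
\begin{equation}\label{guo}
\int_\X\phi^2|E_T|^2d\mu=\frac6\pi\log(tT)+O\big((\log(t+T))^{1/2+\varepsilon}\big).
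\end{equation}
He also noted an unconditional formula in the range $t\le T^{1-\varepsilon}$. We prove one in all ranges, with a power saving in $T$.

Let $\zeta^*(s)$ and $\Lambda(s)$ be the completions of $\zeta(s)$ and $L(s,\Sym^2\phi)$, and put
\begin{multline*}
\mathcal R(\phi,T)=\frac6\pi\Big(\frac{\Lambda'}{\Lambda}(1)+2\Re\frac{{\zeta^*}'}{\zeta^*}(1+2iT)-2\frac{{\zeta^*}'}{\zeta^*}(2)+\frac{\gamma-\log4\pi}2\Big)\\
+\Re\frac{\zeta^*(1+2iT)^2\Lambda(1+2iT)}{\zeta^*(1-2iT)\zeta^*(2+4iT)\Lambda(1)} .
\end{multline*}
This is an explicit form of the regularized main term in \cite{Guo}.

\begin{theorem}\label{main}
There is an absolute $\delta>0$ such that, for every $\phi$ and every $T\ge2$,
\[
\int_\X\phi^2|E_T|^2d\mu=\mathcal R(\phi,T)+O\big(T^{-\delta}(\log t)^{1/2}\big).
\]
The implied constant is absolute.
\end{theorem}

\begin{corollary}\label{cor}
Let $\mathcal L=\log(tT)+\frac{L'}L(1,\Sym^2\phi)$. Then
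\[
\int_\X\phi^2|E_T|^2d\mu=\frac6\pi\Big(\mathcal L+2\Re\frac{\zeta'}\zeta(1+2iT)+\gamma-2\log2\pi-2\frac{\zeta'}\zeta(2)\Big)+O(t^{-2}+T^{-\delta}\log t).
\]
As $T\to\infty$ we have $\mathcal L\asymp\log(tT)$ and $\int_\X\phi^2|E_T|^2d\mu\sim\frac6\pi\mathcal L$, uniformly in $\phi$.
\end{corollary}

\begin{remark}
Under GRH and GRC one has $\mathcal R(\phi,T)=\frac6\pi\log(tT)+O((\log tT)^\varepsilon)$ by \cite[\S3.1]{Guo}, so Theorem \ref{main} contains \eqref{guo}. Without hypotheses, the main term of \eqref{guo} is correct along a sequence with $T\to\infty$ if and only if $\frac{L'}L(1,\Sym^2\phi)=o(\log tT)$.
\end{remark}

\begin{remark}
Our $\delta$ is very small. We have not been able to remove the factor $(\log t)^{1/2}$, which matters only when $T\le(\log t)^{1/\delta}$.
\end{remark}

\subsection{Ideas of the proof}
The error term is $\int\phi^2\G$, where $\G$ is the square-integrable part of $|E_T|^2$. Taking absolute values in its spectral expansion gives no decay, so we look for cancellation geometrically.

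We first subtract from $E_T$ its large plane waves $(\Im\gamma z)^{1/2\pm iT}$. Products of two such waves are treated by Hecke amplification, in the spirit of \cite{IS,BL}. A bound of Jutila and Motohashi shows that what remains is evenly spread over all directions, in an $L^4$ sense.

On small discs both forms resemble Euclidean waves, and their correlation becomes a quadrilinear form on a planar web. For $t\ne T$ the curvature of the web gives a power saving. This step is inspired by the smoothing inequalities of Bourgain \cite{Bo} and Christ \cite{Ch1,Ch2}, and we prove the version we need directly. For $t$ close to $T$ the four frequencies occur in opposite pairs, as in \cite{Zhu}. There we use the subconvexity bound of Michel and Venkatesh, and a positivity argument over $\mathrm{SO}(2)$-types in the spirit of \cite{BR}. Uniformity in $t$ comes from a refinement of Ki's method.

\subsection{Plan of the paper}
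Section \ref{s2} contains the preliminaries. In \S\ref{s3} we deduce the results above from three propositions, which are proved in \S\S\ref{s4}--\ref{s6}.

\textbf{Notation.} Put $\ell=\log t$ and $\lambda=t/T$. We fix a small $\eta>0$ and set
\[
Q=T^{\eta^2},\qquad R=T^\eta,\qquad Z=T^{\sqrt\eta}.
\]
The letters $C,c$ denote positive absolute constants, which may change from line to line and do not depend on $\eta$. We may therefore assume $Q^C\le R^c$, $R^C\le Z^c$ and $Z^C\le T^c$ whenever needed. The number $A$ is arbitrarily large, and implied constants may depend on $\eta,\varepsilon,A$. We write $F\lx F'$ for $F\ll T^\varepsilon F'$. A quantity is \emph{negligible} if it is $O(R^CZ^{-c})$. A \emph{bump} is a fixed smooth function of compact support. On $\X$, the letter $y$ denotes the height in the standard fundamental domain. On $\mathbb R^2$ we put $D=-i\nabla$ and $e_\theta=(\cos\theta,\sin\theta)$, and \emph{spectrum} means Fourier support.

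\section{Preliminaries}\label{s2}

\subsection{The microlocal lift}
Let $G=\mathrm{PSL}_2(\mathbb R)$, with Haar measure extending $d\mu$, and let
\[
X_1=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad X_2=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad X_\pm=-i(X_1\pm iX_2),\quad a_s=\exp(sX_1).
\]
A function on $\Gamma\backslash G$ has \emph{type} $k$ if rotating tangent vectors by $\theta$ multiplies it by $e^{ik\theta}$. The derivations $X_\pm$ are mutually adjoint and shift types by $\pm1$. Also $\overline{X_+F}=-X_-\overline F$, and $X_-X_+=\Delta$ in type $0$. A cusp form or unitary Eisenstein series $\psi=\psi_0$ with spectral parameter $r$ generates normalized vectors $\psi_k$ of type $k$ with
\[
X_+\psi_k=\alpha_k(r)\psi_{k+1},\qquad X_-\psi_{k+1}=\alpha_k(r)\psi_k,\qquad \alpha_k(r)=\big(r^2+(k+\tfrac12)^2\big)^{1/2}.
\]
Let $\Pi_I$ be the projection onto the cuspidal and continuous spectrum with $r\in I$. Following Zelditch \cite{Zel} and Wolpert \cite{Wo}, put
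\[
\W(f)=\sum_k\int_{\Gamma\backslash G}f\phi\phi_k,\qquad u_N=N^{-1/2}\sum_{0\le k<N}\phi_k,\qquad \mu_N(f)=\int_{\Gamma\backslash G}f|u_N|^2 .
\]

\begin{lemma}\label{wigner}
Let $1\le M\le\min(K,N)$, and let $f\in C_c^\infty(\Gamma\backslash G)$ have types in $[-M,M]$. Suppose that $|f|+|X_\pm f|/K\le\varpi$ for a function $\varpi$ on $\X$, and put $\mathcal M=\max_{|k|\le N+1}\int\varpi|\phi_k|^2$. Then:
\begin{enumerate}
\item[(i)] $\W(f)\ll M\mathcal M$ and $\W(X_-X_+f-2itX_1f)\ll M^3(1+K/t)\mathcal M$;
\item[(ii)] $\int f\phi_k\overline{\phi_{k'}}=\int f\phi_{k-k'}\phi+O(NK\mathcal M/t)$ for $|k|,|k'|\le N$;
\item[(iii)] $\W(f)=\mu_N(f)+O((M^2/N+MNK/t)\mathcal M)$;
\item[(iv)] $\mathcal M\ll\int\varpi\phi^2$ if $|\nabla\varpi|\le K\varpi$ and $NK\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha_k=\alpha_k(t)$. The first bound in (i) is trivial. For the second, expand
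\[
\sum_{|k|\le M}\int\phi\,(X_-X_+-\alpha_0^2)(f\phi_k)=0
\]
by the Leibniz rule, and use $\alpha_k=t+O(M^2/t)$ and $X_++X_-=-2iX_1$. Both sides of (ii) vanish unless $|k-k'|\le M$. In that case $|\alpha_k-\alpha_{k'}|\le M$, and we iterate the identity
\[
\alpha_{k'}\int f\phi_{k+1}\overline{\phi_{k'+1}}=\alpha_k\int f\phi_k\overline{\phi_{k'}}+\int(X_-f)\phi_{k+1}\overline{\phi_{k'}} .
\]
Expanding $|u_N|^2$ gives (iii). The last identity with $f=\varpi$ and $k=k'$ gives (iv).
\end{proof}

We also apply the lemma to functions whose $j$-th angular derivatives are $\ll_j T^C(M/Q)^j$. Their types outside $[-M,M]$ are discarded at the cost $O(T^{-A})$.

\subsection{The symmetric square}
Let $\lambda_\phi(n)$ be the Hecke eigenvalues, $L_\phi=L(1,\Sym^2\phi)$ and $\mathcal Z(s)=\zeta(s)L(s,\Sym^2\phi)$. The Satake parameters at $p$ have modulus at most $p^{7/64}$ \cite{Kim}. We also have
\begin{equation}\label{sym}
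L_\phi\gg\frac1\ell,\qquad \frac{L'}L(\sigma,\Sym^2\phi)\ll\ell\quad\Big(1\le\sigma\le1+\frac1\ell\Big),\qquad \sum_{p\le t^2}\frac{(1+\lambda_\phi(p)^8)\log p}p\ll\ell .
\end{equation}
The first two bounds come from the zero-free region of \cite{GHL}. The third comes from \cite[Lemma 2.3]{ST} applied to $\Sym^4\phi$. See \cite[Lemma 3.1]{Zen} and its proof.

\subsection{Products of Eisenstein series}
Let $\vartheta(r)=\arg\zeta^*(1+2ir)$. Then $\mathsf E_r=e^{i\vartheta(r)}E_r$ is real, with constant term $\mathsf c_r(y)=2\sqrt y\cos(r\log y+\vartheta(r))$. Put
\[
\G_{r_1,r_2}=\mathsf E_{r_1}\mathsf E_{r_2}-\sum_{\epsilon_1,\epsilon_2=\pm1}e^{i\epsilon_1\vartheta(r_1)+i\epsilon_2\vartheta(r_2)}E(\cdot,1+i\epsilon_1r_1+i\epsilon_2r_2),
\]
defined by continuity when $r_1=r_2$, and let $\G=\G_{T,T}$. By \cite{Za} these functions lie in $L^2(\X)$ and have mean zero, and their spectral coefficients are the regularized triple products. For a Hecke--Maass form or Eisenstein series $\psi$ with parameter $r$, and $|r_i-T|\le T^\varepsilon$, Stirling's formula then gives
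\begin{equation}\label{coef}
|\langle\G_{r_1,r_2},\psi\rangle|^2\ll(r+T)^\varepsilon\frac{|L(\frac12+i(r_1-r_2),\psi)L(\frac12+i(r_1+r_2),\psi)|^2}{(1+r)\,T^{1/2}(1+|r-r_1-r_2|)^{1/2}}\,e^{-\pi(r-r_1-r_2)_+}.
\end{equation}
For arbitrary $r_1,r_2>0$ the same formulas bound $\|\G_{r_1,r_2}\|_2$ polynomially.

\begin{lemma}\label{spec}
Let $|r_i-T|\le T^\varepsilon$.
\begin{enumerate}
\item[(a)] $\|\G_{r_1,r_2}\|_2\lx1$ and $\|\Delta\Pi_{[2T+\sqrt T,\infty)}\G_{r_1,r_2}\|_2\ll T^{-A}$.
\item[(b)] $\|\Pi_I\G_{r_1,r_2}\|_2^2\lx(|I|/T)^{1/2}+T^{-1/6}$ for intervals $I\subset[T^{9/10},3T]$.
\item[(c)] For each $a>0$ there is $a'>0$ with $\|\Pi_{[0,T^{1-a}]}\G\|_2\ll T^{-a'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The continuous spectrum contributes $\lx T^{-1/6}$ to $\|\G_{r_1,r_2}\|_2^2$. Here we use Weyl's bound for the second $L$-function in \eqref{coef} and the fourth moment of $\zeta$ for the first.

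For cusp forms $\psi$ with parameter $r_\psi$, the spectral large sieve gives
\[
\sum_{r_\psi\le K}|L(\tfrac12+iv,\psi)|^4\ll(K^2+v^2)^{1+\varepsilon},
\]
and (a) follows by Cauchy--Schwarz. Jutila and Motohashi \cite[Theorem 1]{JM} proved that
\[
\sum_{K\le r_\psi\le K+H}|L(\tfrac12+iv,\psi)|^4\ll HK^{1+\varepsilon},\qquad H=(K+|v|)^{4/3}K^{-1+\varepsilon},
\]
in a range that includes $|v|\le K^{4/3}$. Summing \eqref{coef} over such windows gives (b). The cuspidal part of (c) is Humphries' bound for the short initial range \cite[\S3.6]{Hu}.
\end{proof}

\subsection{Removing the large plane waves}
Write $\Eis(h)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}h(\Im\gamma z)$. For $Y\le1$ and any $z$, only $O(1/Y)$ cosets satisfy $\Im\gamma z\ge Y$. Fix a smooth increasing $\iota$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. With $h(y)=\iota(Ry)\mathsf c_T(y)$, put
\[
E^\sharp=\Eis(h),\qquad E^\flat=\mathsf E_T-E^\sharp,\qquad E^\natural=\mathsf E_T+E^\sharp,\qquad \mathcal P=(E^\sharp)^2-\Eis(h^2).
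\]

\begin{lemma}\label{flat}
\begin{enumerate}
\item[(a)] $(\Delta-\frac14-T^2)E^\flat\ll RT$ pointwise. Moreover $E^\flat=c_0+\int_0^\infty\omega(r)\mathsf E_r\,dr$, with $c_0\ll T^{-A}$ and $\omega(r)\lx(1+|r-T|)^{-A}$.
\item[(b)] $\|E^\flat\|_4\lx1$, and $\|\Pi_{[(2-u)T,\infty)}(E^\flat)^2\|_2^2\lx u^{1/2}+R^{-1}$ for $0\le u\le1$.
\item[(c)] $\|\G-E^\flat E^\natural-\mathcal P-c_1\|_2\ll R^{-1/2}$ for a constant $c_1\lx1$, and $\int_{y\le4Q}(E^\natural)^4\lx Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $E^\flat$ decays rapidly in the cusp and is orthogonal to cusp forms. We have $(\Delta-\frac14-T^2)E^\flat=\Eis(h_1)$, where $h_1(y)=T\sqrt y\sum_\pm h_\pm(Ry)y^{\pm iT}$ and the $h_\pm$ are supported in $[1,2]$ with bounded derivatives. This gives the first claim. By unfolding,
\[
2\pi(r^2-T^2)\omega(r)=\int_0^\infty h_1(y)\mathsf c_r(y)y^{-2}dy .
\]
The right side is $\ll T(1+|r-T|)^{-A}$. It vanishes at $r=T$ and has derivative $\lx T$ for $|r-T|\le1$. This bounds $\omega$. Pairing with $1$ in place of $\mathsf E_r$ bounds $c_0$.

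(b) Let $f$ be the constant term of $E^\flat-c_0$. Then $f(y)\lx\sqrt y$ by (a). For $y\ge2/R$,
\[
f(y)=-c_0-y\sum_{q\ge1}\varphi(q)\int_{\mathbb R}h\Big(\frac1{q^2y(1+u^2)}\Big)du\ll R^CT^{-1/2}
\]
by stationary phase, and the sum vanishes for $y>R$. Hence $\int_0^\infty f^4y^{-2}dy\lx1/R$.

Put $\widehat E(z,s)=E(z,s)-\frac3{\pi(s-1)}$ and $\widetilde F(s)=\int_0^\infty F(y)y^{-s-1}dy$. Squaring the expansion in (a) gives
\[
(E^\flat-c_0)^2=\iint\omega(r_1)\omega(r_2)\G_{r_1,r_2}\,dr_1dr_2+\frac1{2\pi i}\int_{(1)}\widetilde{f^2}(s)\widehat E(\cdot,s)\,ds+\text{constant}.
\]
By Plancherel's theorem $\int|(y\partial_y)^jf|^2y^{-2}dy<\infty$ for all $j$, and $f$ is constant for $y>R$. So $\widetilde{f^2}$ is continuous and rapidly decreasing on $\frac12\le\Re s\le1$, and holomorphic inside. Move the contour to $\Re s=\frac12$. The second term becomes a constant plus a function of squared norm $\ll\int f^4y^{-2}dy\lx1/R$. The mean of the left side is $\lx1$ by (a). Now (b) follows from Lemma \ref{spec} and Minkowski's inequality.

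(c) In $\Eis(h^2)=\frac1{2\pi i}\int_{(2)}\widetilde{h^2}(s)E(\cdot,s)ds$ move the contour to $\Re s=\frac12$. The residues at $1$ and $1\pm2iT$ add up to $\mathsf E_T^2-\G$ plus a constant $c_1\ll\log T$. The remaining integral has squared norm $\ll\int(h^2-\mathsf c_T^2)^2y^{-2}dy\ll1/R$. Since $\mathsf E_T^2=E^\flat E^\natural+\mathcal P+\Eis(h^2)$, the first claim follows. As $\Eis(h^2)\ll y+\log R$, we also get $\int_{y\le4Q}\mathsf E_T^4\lx Q$. Finally $E^\natural=2\mathsf E_T-E^\flat$.
\end{proof}

\subsection{Majorants and multipliers}
A \emph{majorant} is a function $\varpi\ge0$ on $\X$ with $|\nabla\varpi|\le T\varpi$. Any $F$ is dominated by the majorant $F^\star(z)=\sup_{z'}e^{-Td(z,z')}|F(z')|$. Elliptic regularity on discs of radius $1/T$ in $\mathbb H$ gives
\begin{equation}\label{star}
\|F^\star\|_2\ll\|F\|_2+T^{-2}\|\Delta F\|_2 .
\end{equation}

Identify $x\in\mathbb R^2$ with $x_1X_1+x_2X_2$. Let $m(\xi)=\int k(x)e^{i\xi\cdot x}dx$ be supported in $|\xi|\le5$, with $\partial^jm\ll R^{2j}$. With a radial bump $\Omega$ equal to $1$ near $0$, define
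\[
m_TF(g)=\int_{\mathbb R^2}k(x)\Omega(x/R^3)F(g\exp(x/T))\,dx .
\]
The spherical function with parameter $r$ at distance $d\le1$ is $J_0(rd)+O(d^2)$, uniformly in real $r$, by Mehler's formula. So for radial $m$ the operator $m_T$ multiplies the spectrum of $L^2(\X)$ at $r$ by $m(r/T)$, and constants by $m(0)$, up to negligible errors.

\section{The proof of Theorem \ref{main}}\label{s3}

\subsection{The main term}
Letting $r_1,r_2\to T$ in the definition of $\G_{r_1,r_2}$ gives
\[
|E_T|^2=\G+2\widehat E(\cdot,1)+\frac6\pi\vartheta'(T)+2\Re\big(e^{2i\vartheta(T)}E(\cdot,1+2iT)\big).
\]
By Rankin--Selberg unfolding, $\int\phi^2E(\cdot,s)=\zeta^*(s)\Lambda(s)/(2\zeta^*(2s)\Lambda(1))$. Also $\zeta^*(s)=\frac1{s-1}+\frac12(\gamma-\log4\pi)+O(s-1)$. Hence $\int\phi^2|E_T|^2=\mathcal R(\phi,T)+\int\phi^2\G$, and we must prove
\begin{equation}\label{goal}
\int_\X\phi^2\G\,d\mu\ll\ell^{1/2}T^{-\delta}.
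\end{equation}

\begin{proof}[Proof of Corollary \ref{cor}, assuming Theorem \ref{main}]
The last term of $\mathcal R$ is $\ll T^{-1/2}|\mathcal Z(1+2iT)|/L_\phi$. The modulus of $s(s-1)\zeta^*(s)\Lambda(s)$ increases with $\Re s\ge1$. So by \eqref{sym},
\[
|\mathcal Z(1+2iT)|\ll\mathcal Z(1+1/\log tT)\ll L_\phi\log tT .
\]
Stirling's formula now gives the first assertion. Next, $\frac{\Lambda'}\Lambda(\sigma)=\sum_\rho\Re\frac1{\sigma-\rho}$. Pairing the zeros $\rho$ and $1-\bar\rho$ shows that $\frac{\Lambda'}\Lambda(1)\ge\frac18\frac{\Lambda'}\Lambda(2)=\frac18\ell+O(1)$. With \eqref{sym} this gives $\mathcal L\asymp\log tT$ for large $T$. Finally $\frac{\zeta'}\zeta(1+2iT)=o(\log T)$.
\end{proof}

\subsection{Three propositions}

\begin{proposition}\label{mass}
For every majorant $\varpi$ and every $Y\ge\frac12$,
\[
\int_{y\ge Y}\varpi\phi^2d\mu\lx\ell^{1/2}Y^{-1/4}\|\varpi\|_2 .
\]
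Moreover $\|\phi\|_4\ll t^\varepsilon$.
\end{proposition}

The second assertion is Ki's theorem. The point of the first is that it loses $T^\varepsilon$ and not $t^\varepsilon$.

Let $\chi$ be a smooth function of $y$ with bounded invariant derivatives, equal to $1$ for $y\le Q$ and to $0$ for $y\ge2Q$.

\begin{proposition}\label{pairs}
If $t\ge T/Q$ and $m$ is radial, then $\int_\X\chi\phi^2\,m_T\mathcal P\,d\mu\ll\ell^{1/2}R^CT^{-c}$.
\end{proposition}

The third proposition is Euclidean. Put $\mathcal A_\rho=\{\xi:||\xi|-\rho|\le R^{-4}\}$. A \emph{bulk multiplier} is a radial $m$ with $\partial^jm\ll Q^j$ that vanishes when $|\xi|\ge2$ or $|\xi|$ is within $1/Q$ of $\{0,2,2\lambda\}$, and equals $1$ when $|\xi|\le2$ is at distance at least $2/Q$ from this set. Let $p(\xi)=p_0(R\xi)$, where $p_0$ is a radial bump equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. With a bump $\Omega_0$ on $\mathbb R$ of integral $1$, put
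\[
\mathcal Nw(x)=\sup_\theta\sup_{|x'|\le2}\Big|\frac1R\int\Omega_0(s/R)w(x+x'+se_\theta)\,ds\Big| .
\]

\begin{proposition}\label{euclid}
Let $U,V,\widetilde V$ be Schwartz functions on $\mathbb R^2$, where $V,\widetilde V$ have spectrum in $\mathcal A_1$. Put
\[
B^4=\sup_{1/2\le N\le R}N\int_{|\xi|\ge2-N^{-2}}|\widehat{V^2}(\xi)|^2d\xi .
\]
\begin{enumerate}
\item[(a)] Let $W$ be a bump, $R^{1/3}\le N\le R$ and $F_\theta=W(N(\arg D-\theta))F$. If $F$ has spectrum in $\mathcal A_\rho$ with $\rho\ge1/Q$, then
\[
\Big\|N\int|F_\theta|^2d\theta\Big\|_2^2+N\int\|F_\theta\|_4^4\,d\theta\ll\|F\|_4^4 .
\]
Also $N^2\int\|V_\theta\|_4^4\,d\theta\ll B^4$.
\item[(b)] If $m$ is a bulk multiplier, $Q^{-1}\le\lambda\le Q$, $|\lambda-1|\ge Q^{-1}$, and $U$ has spectrum in $\mathcal A_\lambda$, then
\[
\int U^2\,m(D)(V\widetilde V)\ll R^{-c}B\|\widetilde V\|_4\|U\|_4^2 .
\]
\item[(c)] If $m$ is a bulk multiplier and $\lambda\ge2$, then $\|\mathcal Nm(D)(V\widetilde V)\|_2\ll R^{-c}B\|\widetilde V\|_4$.
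\item[(d)] If $U$ has spectrum in $\mathcal A_1$, then
\[
\int U^2\,(1-p(D))(V\widetilde V)=2\int U\widetilde V\,p(D)(UV)+O(R^{-1/4}B\|\widetilde V\|_4\|U\|_4^2).
\]
\end{enumerate}
\end{proposition}

By \eqref{star} and Proposition \ref{mass}, we may assume that $T$ is large. For each small $\eta$ we prove \eqref{goal}, with some $\delta=\delta(\eta)>0$, in the four ranges
\begin{gather*}
\text{(I) }\lambda\le Q^{-1},\qquad \text{(II) }Q^{-1}\le\lambda\le Q\text{ and }|\lambda-1|\ge Q^{-1},\\
\text{(III) }\lambda\ge Z,\qquad\text{(IV) }|\lambda-1|\le Z^{-1}.
\end{gather*}
This suffices: ranges (I), (II) for $\eta$ and ranges (III), (IV) for $\eta^4$ cover all $\lambda$.

\subsection{Range (I) and a reduction}
We have $\|\nabla\phi^2\|_2^2=\frac43(\frac14+t^2)\|\phi\|_4^4$. In range (I) this gives $\|\Pi_{[T/\sqrt Q,\infty)}\phi^2\|_2\lx Q^{-1/2}$. So \eqref{goal} follows from Lemma \ref{spec}(a),(c), as observed in \cite{Guo}.

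In ranges (II) and (III) let $m$ be a bulk multiplier. In range (IV) let $m$ be $1-p$ times a radial bump equal to $1$ on $|\xi|\le3$. We claim that
\begin{equation}\label{red}
\int\phi^2\G=\mathcal I+O(\ell^{1/2}T^{-\delta}),\qquad\mathcal I=\int\chi\phi^2\,m_T(E^\flat E^\natural).
\end{equation}
By \eqref{star} and Lemma \ref{spec} we have $\|\G^\star\|_2\lx1$ and $\|(\G-m_T\G)^\star\|_2\ll T^{-\delta}$. So Proposition \ref{mass} lets us replace $\G$ by $\chi\,m_T\G$. Now insert Lemma \ref{flat}(c). The constant is harmless because $m(0)=0$. The remainder is harmless because the kernel of $m_T$ gives $\|(m_TF)^\star\|_2\ll Q^C\|F\|_2$. Proposition \ref{pairs} removes $\mathcal P$, and \eqref{red} follows.

\subsection{Passage to the plane and range (II)}\label{transfer}
Put $F^g(x)=F(g\exp(x/T))$. Let $\Omega_Z$ be a multiple of $\Omega(x/Z)$ with $\int\Omega_Z^4=1$. Invariance of Haar measure gives
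\begin{equation}\label{avg}
\int_{\Gamma\backslash G}F=\int_{\Gamma\backslash G}\int_{\mathbb R^2}\Omega_Z^4F^g\,dx\,dg .
\end{equation}
Write $\E$ for the integral over $g$. It is restricted to $y\le3Q$ whenever $E^\natural$ occurs. Let $P_\rho=P(R^4(|D|-\rho))$, where $P$ is a bump on $(-1,1)$ equal to $1$ near $0$, and put
\[
V=P_1(\Omega_Z(E^\flat)^g),\qquad\widetilde V=P_1(\Omega_Z(E^\natural)^g),\qquad U=P_\lambda(\Omega_Z\phi^g).
\]
We use $U$ only in ranges (II) and (IV), and in (IV) we replace $P_\lambda$ by $P_1$. Two facts allow us to pass to the plane.

First, \emph{omitting $P_1$ or $P_\lambda$ changes these functions negligibly in $L^4(dx\,dg)$.} On $|x|\ll Z$, the coefficients of $T^{-2}\Delta$ differ from those of $|D|^2$ by $O(Z/T)$. Hence Lemma \ref{flat} and the interior $L^4$ elliptic estimate show that $(|D|^2-1)(\Omega_Z(E^\flat)^g)$ has norm $\ll R^C/Z$. The operator $(1-P_1)/(|D|^2-1)$ has a kernel of $L^1$ norm $\ll R^C$. The same argument applies to $E^\natural$ and $\phi$.

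Second, \emph{operators $m_T$ become $m(D)$ up to negligible errors.} For $|x|,|x'|\ll Z$ we have $\exp(x/T)\exp(x'/T)=\exp(x''/T)k_\theta$, where $x''=x+x'+O(Z^3/T^2)$ and $k_\theta$ is a rotation by $\theta\ll Z^2/T^2$. The same error bounds hold for derivatives. So the kernel of $m_T$ in these coordinates differs negligibly from that of $m(D)$. Moving a factor $\Omega_Z$ through the kernel costs $R^C/Z$. In particular, by Schur's test, $\Omega_Z^2(m_TF)^g-m(D)(\Omega_Z^2F^g)$ and its derivatives are negligible in $L^2(dx\,dg)$ when $F$ is a product of two of our functions.

Dominate the annuli in the definition of $B$ by smooth multipliers, with $N$ dyadic. Then \eqref{avg}, Lemma \ref{flat} and Proposition \ref{mass} give
\begin{equation}\label{norms}
\E B^4\lx1,\qquad\E\|\widetilde V\|_4^4\lx Q,\qquad\E\|U\|_4^4\lx1 .
\end{equation}
In ranges (II) and (IV) we also obtain
\begin{equation}\label{I}
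\mathcal I=\E\,\chi(g)\int U^2\,m(D)(V\widetilde V)\,dx+\text{negligible}.
\end{equation}
In range (II), Proposition \ref{euclid}(b) and H\"older's inequality give $\mathcal I\ll R^{-c}$.

\subsection{Range (III)}
Let $w=\chi\,m_T(E^\flat E^\natural)$, so that $\mathcal I=\W(w)$. Put
\[
f(g)=\frac1R\int\Omega_0(s/R)w(ga_{s/T})\,ds .
\]
Then $w-f=X_1f_1$, where $f_1(g)=T^{-1}\int\Omega_1(s)w(ga_{s/T})ds$ for a bounded $\Omega_1$ supported in $|s|\ll R$.

Let $\varpi_0$ be the convolution of $|E^\flat E^\natural|1_{y\le3Q}$ with $T^2e^{-Td(z,z')/R^3}$. This is a majorant with $\|\varpi_0\|_2\ll R^C$, and $\nabla^jw\ll T^j\varpi_0$. Each angular derivative of $f$ or $f_1$ costs $O(R)$. Apply Lemma \ref{wigner} with $M=R^2$, $N=\lfloor Z^{1/2}\rfloor$ and $K=T$, together with Proposition \ref{mass}. We find that $\W(X_1f_1)$ and $\W(f)-\mu_N(f)$ are both $\ll\ell^{1/2}R^CZ^{-1/2}$.

Let $f^\circ(z)$ be the maximum of $|f|$ over the fibre of $z$, and let $\varpi=(f^\circ)^\star$. By Lemma \ref{wigner}(iv) and Proposition \ref{mass},
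\[
|\mu_N(f)|\le\frac1N\sum_{0\le k<N}\int\varpi|\phi_k|^2\lx\ell^{1/2}\|\varpi\|_2 .
\]
The norm $\|\varpi\|_2$ is bounded by a constant times the $L^2$ norm of $\sup_{d(z,z')\le1/T}f^\circ(z')$. In the coordinates of \S\ref{transfer}, geodesic segments are straight up to $O(Z^3/T^2)$. Moreover $\mathcal N$ maps $H^2$ to $L^2$ with norm $\ll R^C$. Therefore
\[
\|\varpi\|_2^2\ll\E\|\mathcal Nm(D)(V\widetilde V)\|_2^2+\text{negligible}\ll R^{-c},
\]
by Proposition \ref{euclid}(c) and \eqref{norms}. Thus $\mathcal I\ll\ell^{1/2}R^{-c}$.

\subsection{Range (IV)}
By \eqref{norms}, \eqref{I} and Proposition \ref{euclid}(d),
\[
\mathcal I\ll Q^C\big(R^{-1/4}+\|p_T(\phi E^\flat)\|_2\big).
\]
Since $\phi E^\flat$ has mean zero, the next lemma completes the proof of Theorem \ref{main}.

\begin{lemma}
In range (IV) we have $\|\Pi_{[0,2T/R]}(\phi E^\flat)\|_2^2\lx R^{-1/4}$.
\end{lemma}

\begin{proof}
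Let $\psi$ be a Hecke--Maass form or Eisenstein series with parameter $r$. Suppose first that $r\le Z$. For $|r'-T|\le T^\varepsilon$, unfolding and Stirling's formula give
\[
\langle\phi\mathsf E_{r'},\psi\rangle\lx Z^CT^{-1/2}|L(\tfrac12+ir',\phi\times\psi)|e^{-\frac\pi2(|r'-t|-r)_+}.
\]
Michel and Venkatesh \cite[Theorem 1.2]{MV} proved that $L(\frac12,\pi_1\otimes\pi_2)\ll\mathfrak C(\pi_2)^C\mathfrak C(\pi_1\otimes\pi_2)^{1/4-c}$ for automorphic representations of $\mathrm{GL}_2$ with unitary central characters, where $\mathfrak C$ is the analytic conductor. Take for $\pi_1$ the twist of $\phi$ by $|\det|^{ir'}$. Our $L$-value is then $\ll Z^C(T(1+|r'-t|))^{1/2-c}$. By Lemma \ref{flat}(a), the range $r\le Z$ contributes $\ll Z^CT^{-c}$.

Now let $Z\le r\le2T/R$, $N=\lfloor R^{1/2}\rfloor$ and $I_k=\int E^\flat\phi_k\overline{\psi_k}$. The Leibniz rule gives
\begin{multline*}
\Delta(\phi_k\overline{\psi_k})=(\alpha_k(t)^2+\alpha_{k-1}(r)^2)\phi_k\overline{\psi_k}\\
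-\alpha_k(t)\alpha_k(r)\phi_{k+1}\overline{\psi_{k+1}}-\alpha_{k-1}(t)\alpha_{k-1}(r)\phi_{k-1}\overline{\psi_{k-1}} .
\end{multline*}
Pair this with $E^\flat$. For $|k|<N$ we get $I_{k+1}+I_{k-1}=2aI_k+\epsilon_k$, where $a=(t^2+r^2-T^2)/(2tr)$ and
\[
\epsilon_k\ll\frac{N^2}{Z^2}(|I_{k-1}|+|I_k|+|I_{k+1}|)+\frac1{TZ}\big|\big\langle\phi_k\,(\Delta-\tfrac14-T^2)E^\flat,\psi_k\big\rangle\big| .
\]
Let $\epsilon=N\sum_{|k|<N}|\epsilon_k|$. If $a=\cos\theta$ with $\theta$ real, then $I_k+I_{-k}=2I_0\cos k\theta+O(\epsilon)$. If $|a|>1$, the second differences of $|I_k|$ are at least $-|\epsilon_k|$, so $|I_k|+|I_{-k}|\ge2|I_0|-\epsilon$. In both cases $N|I_0|^2\ll\sum_{|k|\le N}|I_k|^2+N\epsilon^2$. Sum over $\psi$, using Bessel's inequality and Lemma \ref{flat}(a). With $\Pi=\Pi_{[Z,2T/R]}$, this gives
\begin{equation}\label{types}
N\|\Pi(\phi E^\flat)\|_2^2\ll1+\sum_{|k|\le N}\|\Pi(\phi_kE^\flat)\|_2^2 .
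\end{equation}

Let $q(\xi)=q_0(N\xi)$, where $q_0\ge0$ is a radial bump on the unit disc with $q_0(0)=1$. Put $u=q(\cdot-e_0)_T\phi=\sum c_k\phi_k$. In the circle model of the representation, the translate of $\phi$ by $\exp(x/T)$ is $e^{i\lambda x\cdot e_\theta}+O(R^C/T)$ for $|x|\ll R^3$. So $u$ is the function $q(\lambda e_\theta-e_0)$ up to a negligible error, and $|c_k|\gg1/N$ for $|k|\le N$. For these $k$ and $r\le2T/R$, the operator $q_T$ multiplies $\psi_k$ by $1+O(N/R)$. Hence the sum in \eqref{types} is $\ll N^2\|q_T(E^\flat u)\|_2^2$. By \S\ref{transfer}, this equals
\[
N^2\,\E\big\|q(D)\big(V\cdot q(D-e_0)U\big)\big\|_2^2+\text{negligible}.
\]
Only frequencies of $V$ within $2/N$ of $-e_0$ contribute. So the norm is $\ll\|V_\pi\|_4\|U_0\|_4$, in the notation of Proposition \ref{euclid}(a) with a wide bump $W$. The average $\E$ is invariant under rotations, so that proposition gives $\E\|V_\pi\|_4^4\lx N^{-2}$ and $\E\|U_0\|_4^4\lx N^{-1}$. The right side of \eqref{types} is therefore $\lx N^{1/2}$.
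\end{proof}

\section{The mass of \texorpdfstring{$\phi$}{phi} at scale \texorpdfstring{$1/T$}{1/T}}\label{s4}

We prove Proposition \ref{mass}. We may assume that $t$ is large. In this section $a_n=\lambda_\phi(n)L_\phi^{-1/2}$.

\subsection{Hecke eigenvalues in short intervals}

\begin{lemma}\label{short}
For $1\le K\le N\le2t$,
\[
\sum_{\substack{n,n'\le N\\|n-n'|\le K}}a_n^2a_{n'}^2\ll NK(t/K)^\varepsilon\ell .
\]
\end{lemma}

\begin{proof}
In $\sum_{p\le2t}\lambda_\phi(p)^4/p$, the primes $p\le\sqrt\ell$ contribute $O(\ell^{1/4})$. The others contribute $O((\ell/\log\ell)^{1/2})$ by Cauchy--Schwarz and \eqref{sym}. Higher prime powers contribute $O(1)$. Hence
\begin{equation}\label{crude}
\sum_{n\le N}a_n^4\le N\sum_{n\le2t}\frac{a_n^4}n\ll Ne^{o(\sqrt\ell)} .
\end{equation}
This proves the lemma when $t/K\ge e^{\sqrt\ell/4}$.

Otherwise we use a device familiar from the work of Wirsing and Hal\'asz. Write $\mathcal Z(s)=\sum f(n)n^{-s}$ and $-\mathcal Z'/\mathcal Z(s)=\sum\Lambda_f(d)d^{-s}$. Then $f(n)\ge\lambda_\phi(n)^2$ and $\Lambda_f\ge0$. By \eqref{sym},
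\[
\sum_{n\le t^2}\frac{f(n)}n\ll\ell L_\phi,\qquad\sum_{p^j\le t^2}\frac{\Lambda_f(p^j)^2}{p^j\log p}\ll\ell .
\]
Put $d_0=e^{\sqrt\ell}$ and $\rho=d_0^{-1/2}$, and define
\[
F(v)=\frac1\rho\sum_{|\log n-v|\le\rho}\frac{f(n)}n,\qquad\Psi(v)=\frac1\rho\sum_{\substack{d_0<d\le t^2\\|\log d-v|\le\rho}}\frac{\Lambda_f(d)}d .
\]
Cauchy--Schwarz and the Brun--Titchmarsh inequality give $\|\Psi\|_2^2\ll\ell$. Cauchy--Schwarz also gives $\sum_{d\le d_0}\Lambda_f(d)/d\ll\ell^{3/4}$. Since $f\cdot\log=\Lambda_f*f$, for $\ell/2\le v\le\ell+2$ we have
\[
\ell F(v)\ll\sum_{d\le d_0}\frac{\Lambda_f(d)}dF(v-\log d)+\sum_{n\le t^2}\frac{f(n)}n\Psi(v-\log n).
\]
Let $w(v)=e^{(v-\ell)/\sqrt\ell}1_{v\le\ell+2}$. The range $v\le\ell/2$ contributes $\ll e^{-\sqrt\ell/2}\rho^{-1/2}\ell L_\phi\ll L_\phi$ to $\|wF\|_2$. Minkowski's inequality now yields
\[
\|wF\|_2\ll\ell^{-1/4}\|wF\|_2+\ell^{1/2}L_\phi,
\]
so $\|wF\|_2^2\ll\ell L_\phi^2$. Finally, $\rho N\le K$ and $\log N\ge\ell-\sqrt\ell$. So the sum in the lemma is
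\[
\ll KL_\phi^{-2}\int_0^{2N}F(\log x)^2dx\ll KNL_\phi^{-2}\|wF\|_2^2\ll KN\ell.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{mass}}
Let $\mathcal F_H$ be the Fej\'er kernel of order $H$ on $\mathbb R/\mathbb Z$, acting in the variable $x$. Define the seminorm
\[
[S]=\Big(\int_Y^{2Y}\!\!\int_0^1(\mathcal F_H*|S|^2)^2d\mu\Big)^{1/4}.
\]
We show that
\begin{equation}\label{fejer}
[\phi]^4\ll\min(H,t)^\varepsilon\,\ell\,Y^{-1/2}\qquad(Y\ge\tfrac12).
\end{equation}
For $H=\lceil T\rceil$, every majorant satisfies $\varpi\ll\mathcal F_H*\varpi$ on $y\ge\frac12$. So the first assertion follows from \eqref{fejer} by Cauchy--Schwarz and dyadic summation. The second follows on letting $H\to\infty$.

We adapt the argument of \cite{Ki}. It suffices to treat
\[
\sqrt y\sum_{1\le n\le t/Y}a_ne^{\pi t/2}K_{it}(2\pi ny)e^{2\pi inx},
\]
since the terms $n>t/Y$ contribute $O(e^{-y})$ and negative $n$ give the conjugate. In particular we may assume $Y\le t$. By the uniform asymptotics of \cite{Ba}, recalled in \cite[\S2]{Ki},
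\[
e^{\pi t/2}K_{it}(u)=1_{u\le t-t^{2/5}}\frac{\sqrt{2\pi}\,\sin\Theta(u)}{(t^2-u^2)^{1/4}}+r(u),
\]
where $\Theta'(u)=-\sqrt{t^2-u^2}/u$ and $r(u)\ll t^{-1/3}(1+t^{-2/5}|u-t|)^{-1}$. By the Hausdorff--Young and H\"older inequalities and \eqref{crude}, the part coming from $r$ has fourth power seminorm at most
\[
\sup_y\Big(\sum_n|r(2\pi ny)|^{4/3}\Big)^2\sum_na_n^4\int_Y^{2Y}|r(2\pi ny)|^{4/3}dy\ll t^{-14/15+\varepsilon}\Big(1+\frac{t^{2/5}}Y\Big)^2\ll Y^{-1/2}.
\]

Split the main part according to the sign in $e^{\pm i\Theta}$ and the dyadic size $\sigma$ of $(1-u^2/t^2)^{1/2}$. Let $S_\sigma$ be one piece. Expanding $[S_\sigma]^4$ gives a sum over $(n,n+h,n+k,n+h+k)$ with $|h|\le H$ and $|h|,|k|\ll t\sigma^2/Y$. In each term $y$ runs over an interval of length $\ll Y\sigma^2$, and the amplitude is monotone and $\ll(t\sigma)^{-2}$. The derivative of the phase is
\[
\pm\int_0^h\!\!\int_0^k\frac{4\pi^2yt^2\,ds\,ds'}{(t^2-4\pi^2y^2(n+s+s')^2)^{3/2}} .
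\]
This is monotone in $y$ and of size $|hk|Y/(t\sigma^3)$. By the first derivative test, the $y$-integral is $\ll Yt^{-2}\min(1,t\sigma/(Y^2|hk|))$.

By Lemma \ref{short}, the terms with $hk=0$ contribute $\ll\ell(t^{-1}+\sigma^2/Y)^{1-\varepsilon}$. For the others we use
\[
2|a_na_{n+h}a_{n+k}a_{n+h+k}|\le a_n^2a_{n+k}^2+a_{n+h}^2a_{n+h+k}^2
\]
and apply Lemma \ref{short} to dyadic ranges of $k$. Each $h\ne0$ then contributes $\ll\ell(\sigma/(Y^2|h|))^{1-\varepsilon}$. Thus
\[
[S_\sigma]^4\ll\min(H,t)^\varepsilon\ell\,\big((\sigma/Y)^{1/2}+t^{-2/3}\big).
\]
Summing $[S_\sigma]$ over the $O(\ell)$ values of $\sigma$ proves \eqref{fejer}.\qed

\section{Products of two plane waves}\label{s5}

We prove Proposition \ref{pairs}. Compactly supported functions on $G$ are identified with their sums over $\Gamma$.

\subsection{Localization}
The function $\mathcal P$ is the sum of $h(\Im\gamma z)h(\Im\gamma'z)$ over pairs of distinct cosets. After a partition of unity, $O(R^C)$ pairs contribute, and their bottom rows $(c_1,d_1)$, $(c_2,d_2)$ are $O(R^C)$. By Taylor's formula, $m_T$ multiplies a wave $\sigma e^{iT\Phi}$ by a smooth function of $\nabla\Phi$, up to $O(R^C/T)$. It therefore suffices to bound
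\[
J=\int_{\mathbb H}\sigma e^{iT\Phi}\phi^2d\mu=\W(\sigma e^{iT\Phi}),\qquad\Phi=\pm\log\Im\gamma z\pm\log\Im\gamma'z .
\]
Here $\nabla^j\sigma\ll R^{C(j+1)}$, and $\sigma$ is supported within distance $C\log R$ of $i$. Let $\mathcal K\subset G$ be the set of tangent vectors over a slightly larger disc.

Put $\epsilon=T^{-c_*}$ with a small absolute $c_*>0$, and let $\nu=\mu_N$ with $N=\lfloor T^{1/4}\rfloor$. Let
\[
q=X_1\Phi+|\nabla\Phi|^2/(2\lambda).
\]
For an amplitude $f$ with $j$-th derivatives $\ll(R/\epsilon)^{C(j+1)}$ we have
\[
(X_-X_+-2itX_1)(fe^{iT\Phi})=2tTqfe^{iT\Phi}+O((R/\epsilon)^C(t+T)).
\]
Let $f=\sigma P(q/\epsilon)$, with the bump $P$ of \S\ref{transfer}. Lemma \ref{wigner}(i), applied to $q^{-1}(\sigma-f)e^{iT\Phi}$ with constant $\varpi$, gives $J=\W(fe^{iT\Phi})+O(T^{-1/2})$. If $f_k$ is the component of $f$ of type $k$, then
\[
\W(fe^{iT\Phi})=\int_{\mathbb H}e^{iT\Phi}\phi\sum_kf_{-k}\phi_k\,d\mu .
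\]
By Lemma \ref{wigner}(ii),(iii), the squared norm of $\sum_kf_{-k}\phi_k$ is $\nu(|f|^2)+O(T^{-1/5})$. Hence
\begin{equation}\label{J}
|J|^2\ll R^C\big(\nu\{g\in\mathcal K:|q|\le\epsilon\}+T^{-1/5}\big).
\end{equation}

We need two properties of $\nu$.
\begin{enumerate}
\item[(1)] By Lemma \ref{wigner}(i),(iii), $\nu(f(\cdot\,a_s))=\nu(f)+O(T^{-1/5})$ for amplitudes $f$ as above and $e^{|s|}\le1/\epsilon$.
\item[(2)] By Lemma \ref{wigner}(iv) and Proposition \ref{mass}, the mass over $\{y\ge Y\}$ is $\lx(\ell/Y)^{1/2}$. Likewise, for $\epsilon'\ge\epsilon$, the mass in $\mathcal K$ over the $\epsilon'$-neighbourhood of a geodesic is $\ll R^C(\ell\epsilon')^{1/2}$.
\end{enumerate}

\subsection{Amplification}
Use the coordinate $w=\pm(c_1z+d_1)/(c_2z+d_2)\in\mathbb H$. Let $H$ be the generator of the dilations of $w$. It is a rational element of $\mathfrak{sl}_2$ of height $\ll R^C$. Normalize the invariant form by $\langle X_1,X_1\rangle=1$, and put $x_1(g)=\langle H,\Ad(g)X_1\rangle$. This function is constant along geodesics.

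\begin{lemma}\label{amp}
For $a\in\mathbb R$ and $\epsilon\le\epsilon_1\le1$, the set $S=\{g\in\mathcal K:|x_1(g)-a|\le\epsilon_1\}$ satisfies $\nu(S)\ll\ell^{1/2}R^C\epsilon_1^c$.
\end{lemma}

\begin{proof}
A geodesic with endpoints $w_1,w_2$ has $x_1^2-1=4w_1w_2/(w_1-w_2)^2$. Suppose $|a^2-1|\le\epsilon_1^{1/2}$. Then every geodesic through $S$ has an endpoint within chordal distance $O(\epsilon_1^{1/4})$ of one of the cusps $w=0,\infty$. At one of the times $\pm s$, where $e^s=\epsilon_1^{-1/4}$, its height in $\X$ is $\epsilon_1^{-1/4}R^{O(1)}$. The claim follows from (1) and (2).

Now let $|a^2-1|>\epsilon_1^{1/2}$. Since $\lambda_\phi(p)^2-\lambda_\phi(p^2)=1$, we can choose signs so that $\mathcal T=\sum_{L\le p\le2L}(\pm T_p\pm T_{p^2})$ has eigenvalue $\gg L/\log L$ on $u_N$. The Hecke relations give $\mathcal T^2=\sum y_nT_n$ with $\sum|y_n|n^{-1/2}\ll L$, where each $n$ has at most four prime factors. Apply Cauchy--Schwarz to $\langle u_N,\mathcal T(1_Su_N)\rangle$ and unfold. We get
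\[
\Big(\frac L{\log L}\Big)^2\nu(S)^2\ll\sum_n\frac{|y_n|}{\sqrt n}\sum_{\substack{\gamma\in M_2(\mathbb Z)\\\det\gamma=n}}\nu(S\cap\gamma S).
\]
Only matrices with entries $\ll(LR)^C$ contribute. Those with $\Ad(\gamma)H=\pm H$ are diagonal or antidiagonal in the coordinate $w$. By the divisor bound there are $O(R^C)$ of them for each $n$, and each has $\nu(S\cap\gamma S)\ll R^C$.

For any other $\gamma$, the element $\Ad(\gamma)H$ is rational of height $\ll(LR)^C$ and is not proportional to $H$. Choose linear coordinates $(x_1,\xi_1,\xi_2)$ for $\Ad(g)X_1$ with $\xi_1\xi_2=1-x_1^2$. After possibly exchanging $\xi_1$ and $\xi_2$, on $S\cap\gamma S$ we have $\xi_2=A_1\xi_1+A_2+O((LR)^C\epsilon_1)$ with constants $A_1,A_2$ and $|A_1|\le1$. Thus
\[
A_1\xi_1^2+A_2\xi_1+a^2-1\ll(LR)^C\epsilon_1 .
\]
The constant coefficient exceeds $\epsilon_1^{1/2}$ in modulus, and $\xi_1\ll R^C$. So $\xi_1$ lies in at most two intervals of length $\ll(LR)^C\epsilon_1^{1/4}$, and $S\cap\gamma S$ lies over neighbourhoods of this width of at most two geodesics. By (2),
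\[
\nu(S)^2\ll R^CL^{-1/2}+\ell^{1/2}(LR)^C\epsilon_1^{1/8}.
\]
Take $L=2\epsilon_1^{-c}$ with $c$ small.
\end{proof}

\subsection{Proof of Proposition \ref{pairs}}
Write $w=|w|e^{i\alpha}$, and let $\theta$ be the angle between a tangent vector and the radial direction. Then $x_1=\cos\theta/\sin\alpha$. Put $x_2=-\sin\theta/\sin\alpha$ and $x_3=\cot\alpha$. We have
\[
X_1x_3=x_2,\qquad X_1x_2=x_3,\qquad x_1^2+x_2^2-x_3^2=1,
\]
and $\sin\alpha\gg R^{-C}$ on $\mathcal K$. Up to a constant, $\Phi$ is $\pm2\log|w|$ or $\pm2\log\sin\alpha$.

In the first case $q=2\sin^2\alpha\,(\lambda^{-1}\pm x_1)$, and Lemma \ref{amp} bounds \eqref{J}.

In the second case $q=2\sin^2\alpha\cdot x_3q_1$ with $q_1=\lambda^{-1}x_3\mp x_2$. So $|q|\le\epsilon$ forces $x_3\ll R^C\epsilon^{1/2}$ or $q_1\ll R^C\epsilon^{1/2}$. The first alternative is covered by (2). For the second, note that
\[
|1-x_1^2|=|x_2q_1-x_3X_1q_1| .
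\]
The part where $|X_1q_1|\le\epsilon^{1/4}$ is therefore covered by Lemma \ref{amp} with $a=\pm1$. Since $X_1^2q_1=q_1$, every geodesic spends time $\ll R^C\epsilon^{1/4}$ in the remaining part. Dominating this part by a smooth function and averaging over $0\le s\le1$, we see from (1) that its mass is $\ll R^C\epsilon^{1/4}$. In all cases $J\ll\ell^{1/2}R^CT^{-c}$.\qed

\section{Decorrelation of Euclidean waves}\label{s6}

We prove Proposition \ref{euclid}. Note that $\|V\|_4\ll B$.

\subsection{Sectors: parts (a) and (d)}
Let $\theta$ run over a $1/N$-separated set. On $\mathcal A_\rho$, the multipliers defining $F_\theta$ agree with bumps adapted to boundedly overlapping discs of radius $\asymp r=\rho/N$. Put $k(x)=r^2(1+r^2|x|^2)^{-2}$. The kernels of these bumps, divided by $k$, are almost orthogonal in $L^2(k\,dx)$. Bessel's inequality gives $\sum_\theta|F_\theta|^2\ll k*|F|^2$, as in \cite{Co}. Averaging over rotations of the set gives the first bound in (a).

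For the second, let $V^\theta=e^{N^2(D\cdot e_\theta-1)}V$. On $\mathcal A_1$, the quotient of the multipliers of $V_\theta$ and $V^\theta$ agrees with a bump adapted to an $N^{-2}\times N^{-1}$ rectangle. So $\|V_\theta\|_4\ll\|V^\theta\|_4$. Since $(V^\theta)^2=e^{N^2(D\cdot e_\theta-2)}V^2$, Plancherel's theorem gives
\[
\int\|V_\theta\|_4^4\,d\theta\ll\frac1N\int e^{-N^2(2-|\xi|)}|\widehat{V^2}(\xi)|^2d\xi\ll\frac{B^4}{N^2}.
\]

For (d), view the frequencies $\xi_1,\dots,\xi_4$ of $U,U,V,\widetilde V$ as complex numbers with sum zero. Since $1/\xi_j=\overline{\xi_j}+O(R^{-4})$,
\[
(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_2+\xi_3)=-\xi_1\xi_2\xi_3\xi_4\sum_j1/\xi_j\ll R^{-4}.
\]
So one of $p_1=p(\xi_1+\xi_2)$, $p_2=p(\xi_1+\xi_3)$, $p_3=p(\xi_2+\xi_3)$ equals $1$, and
\[
1-p_1=p_2+p_3-p_1p_2-p_1p_3-p_2p_3+p_1p_2p_3 .
\]
The terms $p_2+p_3$ give the main term of (d). Each product is the Fourier transform of a measure of bounded mass. On its support every $\xi_j$ is within $O(1/R)$ of $\pm\xi_3$. Decompose $V$ into sectors of angle $1/R$ and insert the matching wider sectors in the other three factors. H\"older's inequality and (a) give the stated error.

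\subsection{A smoothing inequality}
In part (b) we discard the piece of $m$ supported in $|\xi|>2\lambda$, which does not meet the spectrum of $U^2$, and put $\kappa=1/\lambda$. In part (c) we put $\kappa=0$. Define $\beta=\beta(v)$, of a fixed sign and with $|\beta|<\pi/2$, by
\[
\cos\beta=\frac{\sin\kappa v}\kappa\quad(0<\kappa v<\pi/2),\qquad\text{or }\cos\beta=v\text{ if }\kappa=0 .
\]
Differentiation gives
\begin{equation}\label{beta}
\beta'^2-\kappa^2=\frac{1-\kappa^2}{\sin^2\beta},\qquad\beta''=-(\beta'^2-\kappa^2)\cot\beta .
\end{equation}
Let $\rho(v)=2m(2\cos\beta)|\beta'|$. It is supported in an interval of length $O(1)$. On a $Q^{-C}$-neighbourhood of this interval, the first four derivatives of $\beta$ are $\ll Q^C$, and $|\beta'|,|\beta'\pm\kappa|\gg Q^{-C}$.

For $j=(j_1,j_2)\in\{0,1\}^2$ put $v_j=v+j_1h+j_2k$ and $\omega_j=\omega+\kappa(j_1h-j_2k)$. Let $\prod'$ denote the product over $j$, with the factors $j=01,10$ conjugated. For $M$ on $(\mathbb R/2\pi\mathbb Z)\times\operatorname{supp}\rho$ define
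\[
\|M\|_\Box^4=\int{\prod}'M(\omega_j,v_j)\,d\omega\,dv\,dh\,dk .
\]
If $\kappa>0$, then $8\kappa^3\|M\|_\Box^4$ is the fourth power of the Schatten $4$-norm of $M$, viewed as a kernel in $(\omega+\kappa v,\omega-\kappa v)$. If $\kappa=0$, then $2\pi\|M\|_\Box^4=\|\widehat M\|_4^4$, where $\widehat M(\omega,u)=\int M(\omega,v)e^{iuv}dv$.

Put $L=R^{1/200}$ and $H=L^{-7}$. In this section $\E$ denotes the mean over $s,s'\in[0,L^6/R]$, and $J$ runs over a partition of the circle into arcs of length $\asymp H^2$. For a smooth function $b$ on the circle put
\begin{gather*}
b^*(\theta)=\sup_{|\theta'-\theta|\le1/R}\big(|b(\theta')|+R^{-1}|b'(\theta')|\big),\\
\mathcal D(b)=\E\,1_{|s-s'|\ge3/R}\sum_J\Big|\int_Jb(\theta+s)\overline{b(\theta+s')}\,d\theta\Big|,\qquad\mathsf B(b)=\|b^*\|_4+(R^{1/2}H^2\mathcal D(b))^{1/2}.
\end{gather*}

\begin{lemma}\label{box}
If $M(\omega,v)=\rho(v)b(\omega+\beta)\tilde b(\omega-\beta)$, then $\|M\|_\Box\ll Q^CL^{-1/20}\,\mathsf B(b)\,\|\tilde b^*\|_2$.
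\end{lemma}

\begin{proof}
We first show that $\|M\|_\Box^4\ll Q^CL^{-1}\mathsf B(b)^4$ when $\tilde b^*\le1$. Put $\varphi_j=\omega_j+\beta(v_j)$ and $\psi_j=\omega_j-\beta(v_j)$.

\emph{Step 1: removing $\tilde b$.} Van der Corput's inequality, applied in $h$ and then in $k$, gives
\[
\|M\|_\Box^4\ll H^{-2}\iint_{|h|,|k|\le H}\Big|\iint{\prod}'M(\omega_j,v_j)\,d\omega\,dv\Big|\,dh\,dk .
\]
In the inner integral use $(\varphi_{00},\psi_{00})$ as coordinates, and translate $\varphi_{00}$ by $s$. Then each $\varphi_j$ moves by $s+O(Q^CHs)$ and each $\psi_j$ moves by $O(Q^CHs)$. We have $Hs\le1/(LR)$. Average over $s$ and put $\Xi=\E\prod'b(\varphi_j+s)$. The errors, and the range $\min(|h|,|k|)\le H/L$, are bounded by H\"older's inequality in $\omega$. This gives
\begin{equation}\label{step1}
\|M\|_\Box^4\ll\frac{Q^C}L\|b^*\|_4^4+\frac{Q^C}{H^2}\int_{H/L\le|h|,|k|\le H}|\Xi|\,d\omega\,dv\,dh\,dk .
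\end{equation}

\emph{Step 2: curvature.} Put $d_1=\varphi_{10}-\varphi_{00}$, $d_2=\varphi_{01}-\varphi_{00}$ and $d_3=\varphi_{11}-\varphi_{10}-\varphi_{01}+\varphi_{00}$. These do not depend on $\omega$. Their leading terms are $h(\beta'+\kappa)$, $k(\beta'-\kappa)$ and $hk\beta''$. By Taylor's formula and \eqref{beta},
\[
\frac{\partial(d_1,d_2,d_3)}{\partial(v,h,k)}=hk\big((\beta'^2-\kappa^2)\beta'''-2\beta'\beta''^2+O(Q^CH)\big)=hk\Big(\frac{(1-\kappa^2)^2\beta'}{\sin^6\beta}+O(Q^CH)\Big).
\]
For fixed nonzero $d_1,d_2\ll Q^CH$, the variables $h,k$ are functions of $v$, and $d_3$ is then strictly monotone in $v$. So $(\omega,v,h,k)\mapsto(\varphi_j)$ is injective on the domain in \eqref{step1}, with Jacobian $\gg Q^{-C}H^2L^{-2}$. Its image lies in the set $\Sigma$ where $d_1,d_2\ll Q^CH$ and $d_3\ll Q^CH^2$. The last term of \eqref{step1} is thus $\ll Q^CL^2H^{-4}\int_\Sigma|\Xi|$.

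\emph{Step 3: the mean square of $\Xi$.} Split $\Sigma$ into pieces $\Sigma_I$ according to the arc $I$ of length $\asymp H$ that contains $\varphi_{00}$. Enlarge the range of $\varphi_{11}$ to a union of arcs $J$. Then $|\Sigma_I|\ll Q^CH^5$, and all $\varphi_j+s$ lie in an arc $I^*\supset I$ of length $\ll Q^CH$. Expand $\int_{\Sigma_I}|\Xi|^2$ as a mean over $s,s'$.

The pairs with $|s-s'|\ge3/R$ contribute $\ll\|b\|_4^6\mathcal D(b)$, by integrating over $\varphi_{11}$ first. The other pairs form a proportion $O(L^{-6})$. For each of them, Young's inequality at fixed $d_3$ gives the bound
\[
Q^CH^2\big\||b|^2\big\|_{L^{4/3}(I^*)}^4\ll Q^CH^3\Big(\int_{I^*}|b|^4\Big)^2 .
\]
By Cauchy--Schwarz on each $\Sigma_I$ and summation over $I$,
\[
L^2H^{-4}\int_\Sigma|\Xi|\ll Q^C\big(L^{-1}\|b\|_4^4+L^2H^{-5/2}\|b\|_4^3\mathcal D(b)^{1/2}\big)\ll Q^CL^{-1}\mathsf B(b)^4 .
\]
This settles the case $\tilde b^*\le1$.

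\emph{Step 4: general $\tilde b$.} Normalize $\|\tilde b^*\|_2=1$ and let $\tau=L^{1/5}$. A partition of unity at scale $1/R$ splits $\tilde b=\tilde b_1+\tilde b_2$ with $\tilde b_1^*\ll\tau$ and $|\tilde b_2|\le\tilde b^*1_{\tilde b^*>\tau}$. Then $\|\tilde b_2\|_{4/3}\le\tau^{-1/2}$. The part $\tilde b_1$ contributes $\ll Q^C\tau L^{-1/4}\mathsf B(b)$. Let $M_2$ be the part of $M$ coming from $\tilde b_2$.

If $\kappa=0$, the Hausdorff--Young inequality in $v$ and Young's inequality in $\omega$ give $\|M_2\|_\Box\ll Q^C\|b\|_4\|\tilde b_2\|_{4/3}$. If $\kappa>0$, the kernel $M_2$ has Hilbert--Schmidt norm $\ll Q^C\|b\|_2\|\tilde b_2\|_2$. By Schur's test it has operator norm $\ll Q^C\|b\|_\infty\|\tilde b_2\|_1$. Bilinear interpolation bounds its operator norm by $Q^C\|b\|_4\|\tilde b_2\|_{4/3}$. The Schatten $4$-norm is at most the geometric mean of the operator and Hilbert--Schmidt norms. In both cases $\|M_2\|_\Box\ll Q^C\tau^{-1/4}\|b\|_4$.
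\end{proof}

\subsection{Proof of parts (b) and (c)}
Take $N=R$ and a bump $W$ on $(-1,1)$ of integral $1$, so that $V=R\int V_\theta\,d\theta$. Put $b_x(\theta)=R^{1/2}V_\theta(x)$ and $\tilde b_x(\theta)=R^{1/2}\widetilde V_\theta(x)$. Let $M_x$ be the function of Lemma \ref{box} formed from $b_x$ and $\tilde b_x$. By (a), applied to $W,W',W''$, and Sobolev's inequality,
\[
\int\|b_x^*\|_4^4\,dx\ll B^4,\qquad\int\|\tilde b_x^*\|_2^4\,dx\ll\|\widetilde V\|_4^4 .
\]
If $|s-s'|\ge3/R$, every frequency of $V_{\theta+s}\overline{V_{\theta+s'}}$ has argument $\theta+\frac12(s+s')\pm\frac\pi2+O(1/R)$. So these functions are orthogonal in $L^2(dx)$ for values of $\theta$ in an arc $J$ that are more than $C/R$ apart. It follows that $\|\mathcal D(b_x)\|_{L^2(dx)}\ll H^{-2}R^{-1/2}B^2$. Lemma \ref{box} now gives
\begin{equation}\label{key}
\Big(\int\|M_x\|_\Box^2\,dx\Big)^{1/2}\ll R^{-c}B\|\widetilde V\|_4 .
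\end{equation}

Let $w=m(D)(V\widetilde V)$ and
\[
w_0(x)=R\iint m(e_\theta+e_{\theta'})\,b_x(\theta)\tilde b_x(\theta')\,d\theta\,d\theta'=R\sum_{\pm}\iint M_x(\omega,v)\,d\omega\,dv,
\]
where the sum is over the sign of $\beta$. The function $x\mapsto b_x(\theta)\tilde b_x(\theta')$ has spectrum within $4/R$ of $e_\theta+e_{\theta'}$, where $m$ varies by $O(Q/R)$. Near the support of $m$, each frequency arises from a set of $(\theta,\theta')$ of measure $\ll Q^CR^{-2}$. So Plancherel's theorem and (a) give
\[
\|w-w_0\|_2\ll Q^CR^{-1}B\|\widetilde V\|_4 .
\]
By Cauchy--Schwarz, $\mathcal N$ has $L^2$ norm $\ll R^{1/2}$ on functions with spectrum in $|\xi|\le3$. Thus we may replace $w$ by $w_0$ in both (b) and (c).

For (b), note that $x\mapsto M_x(\omega,v)$ has spectrum within $4/R$ of $2\cos\beta\,e_\omega$. Two points of $\mathcal A_\lambda$ can cancel such a frequency only if their arguments are $\omega\pm(\frac\pi2+\kappa v)+O(Q^C/R)$. Put $a_x(\theta)=R^{1/2}U_\theta(x)$, formed with $N=R/Q^C$ and a bump equal to $1$ near $0$. Then
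\[
\int U^2w_0\,dx=2\sum_\pm\iiint a_x(\omega+\tfrac\pi2+\kappa v)\,a_x(\omega-\tfrac\pi2-\kappa v)\,M_x(\omega,v)\,d\omega\,dv\,dx .
\]
For each $x$ the inner integral is $\ll Q^C\|a_x\|_2^2\|M_x\|_\Box$. So (b) follows from (a) and \eqref{key}.

For (c), put $w_\omega(x)=\int M_x(\omega,v)dv$. Its spectrum lies within $4/R$ of the ray $\{re_\omega:r\ge1/Q\}$. So its average in the direction $e_\theta$, as in the definition of $\mathcal N$, gains a factor $O(Q^{-A})$ unless $|e_\omega\cdot e_\theta|\le Q^2/R$. We discard those terms. Let $k_R(x)=R^{-2}k_1(x/R)$, where $k_1$ is a Schwartz function whose Fourier transform is $1$ on $|\xi|\le4$. Since $\cos\beta=v$,
\[
w_\omega(x)=\int k_R(x-x')\,\widehat M_{x'}\big(\omega,2(x-x')\cdot e_\omega\big)\,dx' .
\]
For the remaining $\omega$, the second argument of $\widehat M_{x'}$ varies by $O(Q^2)$ along the segment of averaging. Let $M^\dagger_{x'}(\omega,u)$ be the supremum of $|\widehat M_{x'}(\omega,\cdot)|$ within distance $O(Q^2)$ of $u$. As $v$ is bounded, Bernstein's inequality gives $\|M^\dagger_{x'}\|_4\ll Q^C\|M_{x'}\|_\Box$. Put $k(x)=R^{-2}(1+|x|/R)^{-10}$. By H\"older's inequality in $\omega$, the contribution to $\mathcal Nw_0(x)$ is, uniformly in $\theta$,
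\[
\ll Q^C\int k(x-x')\Big(R\int M^\dagger_{x'}\big(\omega,2(x-x')\cdot e_\omega\big)^4d\omega\Big)^{1/4}dx' .
\]
Square this, apply Cauchy--Schwarz in $x'$, and then integrate in $x$ using Jensen's inequality. For any $F\ge0$ we have $R\int k(x)F(2x\cdot e_\omega)dx\ll\int F$. So the squared $L^2$ norm is $\ll Q^C\int\|M_{x'}\|_\Box^2\,dx'$, and (c) follows from \eqref{key}.\qed

\end{document}
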